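\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Schramm--Loewner limits in a random growth model\\ without regularisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the aggregate Loewner evolution ALE$(0,\eta)$, a variant of the Hastings--Levitov model in which the attachment rate is a power of the density of harmonic measure. We use no regularisation. For every $\eta\in(-2,-1)$ we prove that the small-particle limit is radial SLE$_\kappa$, for some $\kappa=\kappa(\eta)\in(0,\infty)$. With regularisation above the particle scale, the same model is known to converge to a disk. The reason for the difference is that the attachment distribution condenses spontaneously at the base of the most recent particle. We show that this does not happen for $\eta\in(-1,1)$, so the model has a phase transition at $\eta=-1$.
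\end{abstract}

\section{Introduction}

This paper concerns planar aggregation models that are built from conformal maps, one for each particle. In the HL(0) model of Hastings and Levitov \cite{HL} these maps are independent. In Laplacian growth they are not, because the growth at a boundary point responds to the harmonic measure near that point. Turnbull and Turner \cite{TT} made such a dependence tractable by letting two regions compete, with the feedback acting only through the total harmonic measure of each region. Scaling limits with genuinely local feedback have been obtained after regularisation, where the density of harmonic measure is read at a positive distance from the cluster. We remove the regularisation in a range of parameters for which growth favours the least exposed parts of the boundary, and we find the scaling limit there.

\subsection{Conformal aggregation}

Let $\Delta=\{|z|>1\}$. For $c>0$, let $f_c$ be the conformal map from $\Delta$ onto a slit domain $\Delta\setminus(1,1+d]$ with $f_c(z)=e^cz+O(1)$ at infinity. The slit is a particle of capacity $c$. Its base has two preimages $e^{\pm i\beta}$, where
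\[
\cos(\beta/2)=e^{-c/2},\qquad \beta\sim2\sqrt c\quad\text{as }c\to0.
\]
Given angles $\theta_1,\theta_2,\dots$, put $f^\theta_c(z)=e^{i\theta}f_c(e^{-i\theta}z)$ and
\[
\Phi_n=f_c^{\theta_1}\circ\cdots\circ f_c^{\theta_n},\qquad \Phi_0(z)=z.
\]
The cluster with $n$ particles is $K_n=\C\setminus\Phi_n(\Delta)$.

The map $\Phi_n$ is the solution at time $nc$ of the Loewner equation
\begin{equation}\label{eq:loewner}
\partial_t\Psi_t(z)=z\Psi_t'(z)\,\frac{z+e^{iW_t}}{z-e^{iW_t}},\qquad\Psi_0(z)=z,
\end{equation}
with driving function $W_t=\theta_{\lfloor t/c\rfloor+1}$. If instead $W_t=W_0+\sqrt\kappa B_t$, where $B$ is a Brownian motion and $W_0$ is an independent uniform angle, the solution is radial SLE$_\kappa$ in $\Delta$, introduced by Schramm \cite{Sch}.

\subsection{Harmonic measure and regularisation}

At the boundary point $\Phi_n(e^{i\theta})$, the density of harmonic measure from infinity with respect to arc length is proportional to $|\Phi_n'(e^{i\theta})|^{-1}$. The following model is due to Sola, Turner and Viklund \cite{STV}.

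\begin{definition}[Aggregate Loewner evolution]
In ALE$(0,\eta)$ with regularisation parameter $\sigma\ge0$, the conditional density of $\theta_{n+1}$ given $\theta_1,\dots,\theta_n$ is proportional to $|\Phi_n'(e^{\sigma+i\theta})|^{-\eta}$.
\end{definition}

The case $\eta=0$ is HL(0), which Norris and Turner \cite{NT} showed converges to a disk as $c\to0$. When $\eta=-1$ and $\sigma=0$, particles are attached according to arc length, as in the Eden model.

Disk limits persist under regularisation. Norris, Silvestri and Turner \cite{NST1,NST2} proved this for all $\eta<1$ when $\sigma\ge c^{1/2-\eps}$; for stronger regularisation of HL$(\alpha)$ see \cite{JST}.

Other limits are known when $\sigma$ is positive but very small. For $\eta>1$ the cluster converges to a slit \cite{STV}, or to the Laplacian path model if it starts from several slits \cite{Hig2}. For $\eta<-2$, Higgs \cite{Hig} showed that each particle attaches at one of the two base points of its predecessor. The angles then behave as a simple random walk, and the limit is SLE$_4$. That result is the closest to ours, and the idea of reading a random walk off the base points is taken from it.

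The values $1$ and $-2$ come from the singularities of a single particle. The derivative $f_c'$ has a simple zero at the tip and inverse square-root singularities at the base. So $|f_c'|^{-\eta}$ is integrable on the circle exactly when $-2<\eta<1$. Outside this interval the attachment distribution becomes atomic as $\sigma\to0$. Inside it the model is well defined with $\sigma=0$, and every angle has a density. We know of no scaling limit in the literature for this unregularised model other than the case $\eta=0$.

\subsection{Removing the regularisation}

From now on $\sigma=0$. Our main theorem shows that the SLE phase extends well into the interval where the attachment distribution is integrable.

\begin{theorem}\label{thm:main}
Let $-2<\eta<-1$. There is a constant $\kappa=\kappa(\eta)\in(0,\infty)$ such that the following hold for every $T>0$ as $c\to0$.
\begin{enumerate}
\item[(a)] With probability tending to $1$, for all $c^{-4/5}\le n\le T/c$, the angle $\theta_{n+1}$ lies within $e^{-1/c}$ of $\theta_n+\beta$ or of $\theta_n-\beta$, modulo $2\pi$.
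\item[(b)] The process $(\Phi_{\lfloor t/c\rfloor})_{t\le T}$ converges in distribution to radial SLE$_\kappa$, in the topology of uniform convergence on compact subsets of $[0,T]\times\Delta$.
\end{enumerate}
\end{theorem}

In particular the disk limit of \cite{NST1} fails at $\sigma=0$ for these values of $\eta$. The endpoint $-1$ cannot be improved in part (a).

\begin{theorem}\label{thm:sharp}
Let $-1<\eta<1$. There is a constant $C$ such that, for all $n\ge1$ and $c,\delta\in(0,1/2)$, the expected number of $k\le n$ for which $\theta_{k+1}$ lies within $\delta\sqrt c$ of $\theta_k\pm\beta$ is at most $Cn/\log(1/\delta)$.
\end{theorem}

We do not compute $\kappa(\eta)$, and we do not prove convergence of the clusters as curves. The scaling limit for $-1\le\eta<1$, $\eta\neq0$, is not determined here.

The mechanism differs from that in \cite{Hig}, since no single corner attracts the next particle. A particle attached deep in a fjord splits it in two, and this roughly squares the harmonic measure of the bottom of the fjord. When $\eta<-1$ this makes the bottom more attractive, and the process reinforces itself. The choice between the two new fjords is then biased by their shapes, which depend on the whole past. So the increments of the angles are not independent, and we need a limit theorem for a Markov chain on conformal maps.

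In Section \ref{sec:cond} we show that the attachment distribution condenses, and we prove Theorem \ref{thm:sharp}. In Section \ref{sec:chain} we study the Markov chain that describes the bottom of the active fjord. In Section \ref{sec:limit} we couple it to the growth model and prove Theorem \ref{thm:main}. Section \ref{sec:example} gives the consequence for two competing regions.

Throughout, $C$ denotes a large constant which depends only on $\eta$ and may change from line to line. We write $A\asymp B$ when $B/C\le A\le CB$. We use Koebe's distortion theorem \cite{Pom} in the following form: if $F$ is univalent on a disk of radius $r$, then $|F''/F'|\le C/r$ on the concentric disk of radius $3r/4$.

\section{Condensation estimates}\label{sec:cond}

Put $p=-\eta$ and $\xi_n=-\theta_n$. On the upper half-plane $\HH$, define $F_n(w)=\Phi_n(e^{-iw})$. This function has period $2\pi$ and is univalent on every vertical strip of width $2\pi$. It satisfies
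\[
F_{n+1}(w)=F_n\big(\xi_{n+1}+\varphi(w-\xi_{n+1})\big),
\]
where $y=\varphi(w)$ is the univalent self-map of $\HH$ given by $\cos(y/2)=e^{c/2}\cos(w/2)$. Equivalently,
\begin{equation}\label{eq:phi}
\sin^2(w/2)=\sin^2(\beta/2)+e^{-c}\sin^2(y/2).
\end{equation}
The map $\varphi$ sends $\pm\beta$ to $0$. It sends $[-\pi,\pi]$ onto the contour $\Gamma$ made of $[-\pi,\pi]$ and both sides of a slit $[0,iv_0]$, where $v_0\asymp\sqrt c$. On $\Gamma$ we have $|\varphi'(w)|=J(y)$, where
\[
J(y)=\Big|1+\frac{e^c-1}{\sin^2(y/2)}\Big|^{1/2}.
\]
Thus $J(y)\ge1$ and $J(y)\asymp1+\sqrt c/|y|$ for real $y$, while $J(iv)\asymp v^{-1}\sqrt{c(1-v/v_0)}$ on the slit.

Write $I_\nu(n)=\int_0^{2\pi}|F_n'(x)|^\nu dx$ and $Z_n=I_p(n)$. A change of variables gives
\begin{equation}\label{eq:step}
I_\nu(n+1)=\int_\Gamma|F_n'(\xi_{n+1}+y)|^\nu\,J(y)^{\nu-1}\,|dy|.
\end{equation}
For $\nu=p$, the integrand divided by $Z_{n+1}$ is the conditional density of $y=\varphi(\xi_{n+2}-\xi_{n+1})$. The transition at $p=1$ comes from the sign of the exponent $p-1$.

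\begin{definition}[Regularity]
Let $S\subset\R$ be discrete, and call the components of $\R\setminus S$ \emph{arcs}. For an arc $I$, let $D_I$ be the open disk with diameter $I$; this is a half-plane if $I$ is a half-line. A holomorphic function on $\HH$ is \emph{regular with respect to $S$} if, for each arc $I$, it continues analytically across $I$ and is univalent on $D_I$.
\end{definition}

We use the following standard fact from one-dimensional dynamics \cite[Chapter VI]{dMvS}.
\begin{equation}\label{eq:poincare}
\parbox{0.85\textwidth}{If $\psi:\HH\to\HH$ is univalent and maps an interval $I$ into an interval $I'$, then its Schwarz reflection maps $D_I$ univalently into $D_{I'}$.}
\end{equation}
This is the Schwarz lemma: $D_I$ is the set of points within a fixed hyperbolic distance of $I$ in $\C\setminus(\R\setminus I)$.

Let $S_0=\pi\mathbb Z$. Let $S_n$ consist of the points $\xi_n$ and $\xi_n\pm\beta$, modulo $2\pi$, together with the preimages of $S_{n-1}$ under $\xi_n+\varphi(\cdot-\xi_n)$. It has $3n+2$ points in each period. Put $r_n(w)=\dist(w,S_n)$.

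\begin{lemma}\label{lem:regular}
The function $F_n$ is regular with respect to $S_n$. For $0\le\im w\le1$ and $|\nu|\le2$,
\begin{equation}\label{eq:basic}
\Big|\frac{F_n''(w)}{F_n'(w)}\Big|\le\frac{C}{r_n(w)},\qquad
|F_n'(w)|\le\frac{Ce^{nc}}{r_n(w)},\qquad
|F_n'(w)|^\nu\le\frac{C\,I_\nu(n)}{\im w}.
\end{equation}
Moreover $I_\nu(n)\ge2\pi e^{\nu nc}$.
\end{lemma}

\begin{proof}
Follow an arc $I$ under the maps that make up $F_n$. Either it stays on the real line, or it first leaves the real line by landing on the slit of some particle $k$.

In the first case $F_n=F_0\circ\psi$, where $\psi$ maps $I$ into an interval $I'$ of length $\pi$. The function $F_0$ is univalent and bounded on $D_{I'}$.

In the second case $F_n=F_k\circ\psi$, where $\psi$ maps $I$ into $I'=(\xi_k,\xi_k+\beta)$ or $I'=(\xi_k-\beta,\xi_k)$, modulo $2\pi$. Reflection in the imaginary axis continues $\varphi$ to a univalent map from $D_{I'}-\xi_k$ into $\{y\in\HH:|\re y|<\pi,\ |y|\le C\sqrt c\}$. On this set $F_{k-1}(\xi_k+\cdot)$ is univalent and bounded by $Ce^{nc}$.

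In both cases \eqref{eq:poincare} shows that $F_n$ is univalent on $D_I$ and bounded there by $Ce^{nc}$. Hence $F_n$ is univalent and bounded by $Ce^{nc}$ on a disk of radius $r_n(w)/C$ about $w$. The first two bounds follow from Koebe's theorem and Cauchy's estimate.

By the first bound, $\log|\Phi_n'|$ has at most logarithmic singularities, at finitely many boundary points. So it is the Poisson integral of its boundary values. Jensen's inequality gives the remaining two claims.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Here $|p|<1$. In \eqref{eq:step} with $\nu=p$, the real part of $\Gamma$ contributes at most $Z_n$, because $J\ge1$ there. By \eqref{eq:basic}, the slit contributes at most $CZ_n\int_0^{v_0}v^{-1}J(iv)^{p-1}dv$, and this integral is bounded. So $Z_{n+1}\le CZ_n$.

The event that $\xi_{n+2}$ is within $\delta\sqrt c$ of $\xi_{n+1}\pm\beta$ forces $|y|\le C\sqrt{\delta c}$, by \eqref{eq:phi}. For small $\delta$, the same estimates bound the contribution of this part of $\Gamma$ by $C\delta^{(1-p)/2}Z_n$. So the event has conditional probability at most $C\delta^{(1-p)/2}Z_n/Z_{n+1}$.

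Whenever this conditional probability exceeds $\delta^{(1-p)/4}$, we therefore have $Z_{n+1}\le C\delta^{(1-p)/4}Z_n$. Since $Z_n\ge Z_0e^{-n}$, this happens at no more than $Cn/\log(1/\delta)$ of the first $n$ steps. The other steps contribute at most $n\delta^{(1-p)/4}$ to the expectation.
\end{proof}

For the rest of the paper $1<p<2$. We fix a second exponent $q=(p+2)/2$, and put $b=q/p-1>0$. The next lemma shows that, after a negligible capacity, a substantial part of the attachment distribution lies in a tiny neighbourhood of the chosen point.

\begin{lemma}\label{lem:condense}
Let $n=n_1:=\lceil2c^{-3/4}\rceil$, $\xi=\xi_{n+1}$ and $r=r_n(\xi)$. With probability tending to $1$ as $c\to0$,
\[
r\le\exp(-c^{-10}),\qquad
Z_n\le c^{-C}|F_n'(\xi)|^pr,\qquad
I_q(n)\le c^{-Cn}|F_n'(\xi)|^qr.
\]
\end{lemma}

\begin{proof}
For a general $n\le n_1$, write $\xi=\xi_{n+1}$ and $r=r_n(\xi)$, and put
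\[
m=|F_n'(\xi)|^pr,\quad X=\log\frac{Z_n}{m},\quad r_*=Z_n^{-1/(p-1)},\quad
\Xi_n=\frac{I_q(n)^{1/(q-1)}}{Z_n^{1/(p-1)}}.
\]
On $|y|\le r/2$ we have $|F_n'(\xi+y)|\asymp|F_n'(\xi)|$. In particular $|F_n'(\xi)|^\nu r\le CI_\nu(n)$, and so $X\ge-C$. Split \eqref{eq:step} at $|y|=r/2$, and use the last bound of \eqref{eq:basic} on the slit. Since $1<p<q<2$, we obtain
\begin{equation}\label{eq:twosided}
Z_{n+1}\ge C^{-1}(1+\sqrt c/r)^{p-1}m,\qquad I_q(n+1)\le C(1+\sqrt c/r)^{q-1}I_q(n).
\end{equation}
By induction, $I_q(n)$ and $Z_n$ are almost surely finite. Also,
\begin{equation}\label{eq:Xi}
\log\Xi_{n+1}\le\log\Xi_n+C+X/(p-1).
\end{equation}

We first show that $X\le C\log(1/c)$ throughout. The definitions give the identity
\begin{equation}\label{eq:identity}
\log\frac{I_q(n)}{|F_n'(\xi)|^qr}=(q-1)\log\Xi_n+\frac qpX+b\log\frac r{r_*}.
\end{equation}
The left side is at least $-C$. By \eqref{eq:basic} we have $m\le Cr^{1-p}$, that is, $(p-1)\log(r/r_*)\le X+C$. These two facts give
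\[
|\log(r/r_*)|\le C(1+|X|+\log^+\Xi_n).
\]
On the other hand,
\[
\E\bigg[\frac{e^X}{(1+|\log(r/r_*)|)^2}\,\bigg|\,\xi_1,\dots,\xi_n\bigg]
=\int_0^{2\pi}\frac{dx}{r_n(x)\,(1+|\log(r_n(x)/r_*)|)^2}\le C(n+1).
\]
By Markov's inequality, with probability at least $1-Cn_1^2c^2$, the random variable on the left is at most $c^{-2}$ for all $n\le n_1$. On this event, $\log\Xi_n\le1/c$ implies $X\le C\log(1/c)$. Induction using \eqref{eq:Xi} then gives, for small $c$ and all $n\le n_1$,
\[
X\le C\log(1/c),\qquad\log\Xi_n\le C(n+1)\log(1/c).
\]
With \eqref{eq:identity}, this proves the last two claims.

It remains to show that $Z_n$ becomes very large. Let $\pi_n$ be the conditional law of $\xi_{n+1}$. On the real line $J\ge1$, and $J^2\ge5$ for $|y|\le\sqrt c$. So \eqref{eq:step} gives
\[
Z_{n+1}\ge Z_n\big(1+C^{-1}\pi_n([\xi-\sqrt c,\xi+\sqrt c])\big).
\]
Divide the circle into at most $7/\sqrt c$ intervals of length at most $\sqrt c$. With conditional probability at least $1/2$, the interval containing $\xi$ has $\pi_n$-measure at least $\sqrt c/14$. Hence, with probability tending to $1$, we have $\log Z_n\ge c^{-1/5}$ for $n\ge c^{-3/4}$.

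Now $r^{1-p}\ge m/C$ and $m\ge c^CZ_n$. So \eqref{eq:twosided} gives $Z_{n+1}\ge c^CZ_n^2$, and $\log Z_n$ grows geometrically for $c^{-3/4}\le n\le n_1$. Thus $\log Z_{n_1}\ge c^{-11}$. The first claim follows from $r^{p-1}\le c^{-C}/Z_{n_1}$.
\end{proof}

\section{The limit chain}\label{sec:chain}

Near a base point, $\varphi$ is approximately a square root, and $J(y)$ is approximately a multiple of $1/|y|$. Replacing these approximations by equalities gives a Markov chain which does not involve $c$. Let $Q_+$ and $Q_-$ be the first and second quadrants. They are the images of $\HH$ under $j_+(w)=\sqrt w$ and $j_-(w)=i\sqrt w$.

\begin{definition}[Limit chain]
A \emph{state} is a pair $(F,S)$ with the following properties. The set $S\subset\R$ is finite and $\dist(0,S)=1$. The function $F$ is univalent on $\HH$ and regular with respect to $S$, and $|F'(0)|=1$. Finally,
\[
M_\nu=\int_\R|F'(x)|^\nu dx<\infty\qquad\text{for }\nu=p,q.
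\]
A \emph{symbol} is a pair $(s,y)$ with $s=\pm1$ and $y\in\partial Q_s$. From the state $(F,S)$, choose a symbol with density $|F'(y)|^p|y|^{1-p}/W_p$ with respect to arc length, where
\[
W_\nu=\sum_s\int_{\partial Q_s}|F'(y)|^\nu|y|^{1-\nu}|dy|.
\]
Put $S'=j_s^{-1}(\{0\}\cup(S\cap\partial Q_s))$, $w_y=j_s^{-1}(y)$ and $\rho=\dist(w_y,S')$, and let
\[
\mathsf T(w)=j_s(w_y+\rho w).
\]
The new state is $\big(F\circ \mathsf T/|(F\circ \mathsf T)'(0)|,\ (S'-w_y)/\rho\big)$.
\end{definition}

The origin marks the point where a particle is about to be attached. The sign $s$ records on which side of that particle the next one lands.

The new function is regular with respect to the new set. For arcs that $j_s$ maps into $\R$, this follows from \eqref{eq:poincare}. For the remaining arc, $j_s$ continues to a univalent map from a slit plane onto $\HH$. Since $\rho\le|w_y|=|y|^2$, we also have
\begin{equation}\label{eq:T}
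|\mathsf T(w)|\le|y|(1+|w|)^{1/2},\qquad1+|\mathsf T(w)|\le(1+|y|)(1+|w|).
\end{equation}

Write $r(w)=\dist(w,S)$. As in Lemma \ref{lem:regular}, $|F''/F'|\le C/r$ on $\overline\HH\setminus S$. So $\log|F'|$ has at most logarithmic growth at $S$ and at infinity, and is the Poisson integral of its boundary values. Hence $|F'(iv)|^\nu\le M_\nu/v$. Since also $|F'|\asymp1$ on $|y|\le1/2$, we get
\begin{equation}\label{eq:W}
C^{-1}\le W_\nu\le CM_\nu,\qquad\PP(|y|>R)\le CM_pR^{1-p}\quad(R\ge1).
\end{equation}

Let $\tilde r=\min(|y|,r(y))$. This is the distance from $y$ to the ends of its arc of $\partial Q_s$, and $\rho\asymp|y|\tilde r$. Define the mass near $y$ and its logarithmic cost by
\[
u_\nu=|F'(y)|^\nu|y|^{1-\nu}\tilde r,\qquad Y=\log(W_p/u_p)\ge-C.
\]
A change of variables gives
\begin{equation}\label{eq:Mnew}
M_\nu^{\rm new}\le CW_\nu/u_\nu,\qquad u_q=u_p^{q/p}(|y|\tilde r)^{-b}.
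\end{equation}
In particular the chain is well defined. We measure the complexity of a state by
\[
V=|S|+X+X',\qquad X=\log^+M_p,\qquad X'=\log^+M_q.
\]
A subscript $k$ refers to the $k$th symbol and to the state it produces.

\subsection{Recurrence}

A state can have many deep points competing for the next particle. The following lemma shows that this cannot last. The idea is that choosing one of many points is costly only if many others are then discarded.

\begin{lemma}\label{lem:tight}
There is a constant $C_1$ such that, for every initial state and every $t\ge0$, with probability at least $1-e^{-t}$,
\[
V_k+\sum_{j=1}^k\big(X_j+Y_j^++\log^+|y_j|\big)\le C_1(V_0+k+t)\qquad\text{for all }k.
\]
\end{lemma}

\begin{proof}
Let $d_j$ be the smaller of the numbers of points of the $j$th set $S$ to the left and to the right of $0$. The next step discards all points on one side and adds one. Hence $\sum_{j\le k}d_j\le V_0+k+1$, and the $k$th set has at most $V_0+k$ points.

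Put $\omega_j=(1+d_j)^{-2}(1+|\log\tilde r_j|)^{-2}$. For each sign, a given value of $d_j$ corresponds to at most two arcs. So, conditionally on the past,
\[
\E[e^{Y_j}\omega_j]=\sum_s\int_{\partial Q_s}\frac{\omega_j}{\tilde r_j}\,|dy|\le C.
\]
Together with \eqref{eq:W}, this shows that
\[
E_j=\max\big\{0,\ Y_j+\log\omega_j,\ (p-1)\log^+|y_j|-X_{j-1}\big\}
\]
satisfies $\E[e^{E_j/2}\mid\text{past}]\le C$. By the maximal inequality for supermartingales, with probability at least $1-e^{-t}$ we have $\sum_{j\le k}E_j\le Ck+2t$ for all $k$. The rest of the argument is deterministic.

Let $A=\sum_{j\le k}(1+Y_j^+)$ and $A'=V_0+A+t$. By \eqref{eq:Mnew}, $X_j\le C+Y_j^+$. Therefore
\[
\sum_{j\le k}X_j+\sum_{j\le k}\log^+|y_j|\le CA'.
\]
By \eqref{eq:W} and \eqref{eq:Mnew}, and since $\tilde r\le|y|$,
\[
\log M_{q,j}\le\log M_{q,j-1}+C+\frac qpY_j+2b\log^+|y_j|-b\log^+(1/\tilde r_j).
\]
As $M_q\ge1/C$ always, summing gives $X_k'+\sum_{j\le k}|\log\tilde r_j|\le CA'$.

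Finally, $Y_j^+\le E_j+2\log(1+d_j)+2\log(1+|\log\tilde r_j|)$. Using $\log(1+x)\le\eps x+C_\eps$, we obtain
\[
A\le C\eps A'+C_\eps(k+t).
\]
For small $\eps$ this gives $A\le C(V_0+k+t)$, and the lemma follows.
\end{proof}

We next single out a block of symbols after which the past is almost forgotten.

\begin{definition}[Reset]
A \emph{reset} is a block of $k_0$ symbols with
\[
s_1=+,\ \ y_1\in[\eps,2\eps];\qquad s_2=-,\ \ s_3=\dots=s_{k_0}=+;\qquad y_j\in[i/4,i/2]\ \ (j\ge2).
\]
The constants $k_0\ge3$ and $\eps\le1/8$ are fixed in the next lemma.
\end{definition}

Let $\Lambda=\{z\in\overline\HH:|\re z|\le\im z+1/4\}$, and let $\|G\|=\sup_{w\in\HH}|G'(w)|\im w$ be the Bloch seminorm. By the Schwarz--Pick lemma, $\|G\circ\psi\|\le\|G\|$ for every holomorphic self-map $\psi$ of $\HH$.

\begin{lemma}\label{lem:reset}
The constants $k_0$ and $\eps$ can be chosen so that the following hold, where $g=\mathsf T_1\circ\dots\circ \mathsf T_{k_0}$ is the composite map of a reset.
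\begin{enumerate}
\item[(i)] The map $g$ and the set $S$ after the reset depend only on its symbols. We have $g(\overline\HH)\subset\Lambda$, and $V\le K_*$ after the reset, for a constant $K_*$.
\item[(ii)] Let $G$ be regular with respect to a set at distance $1$ from $0$. Then $\|G\circ g\|\le\|G\|/2$, and $|G(z)-G(0)|\le C\|G\|\log(2+|z|)$ on $\Lambda$.
\item[(iii)] If $X_0\le K$, the law of the first $k_0$ symbols is at least $\delta(K)>0$ times the uniform law on resets.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $y_j=iv_j$ for $j\ge2$. At each step the point of $S'$ nearest to $w_y$ is $0$. So
\[
\mathsf T_1(w)=y_1\sqrt{w+1},\qquad \mathsf T_2(w)=iv_2\sqrt{w+1},\qquad \mathsf T_j(w)=v_j\sqrt{w-1}\quad(j\ge3).
\]
The first two steps discard every point of the original set $S$. Their composite maps $\HH$ onto $\{z\in Q_+:\re z^2<y_1^2\}$, which lies in $\Lambda$.

Thus $g=y_1g_0$, where $g_0$ belongs to a compact family. With $\gamma=2^{-k_0}$, we have $|g_0(w)|\asymp|w|^\gamma$ and $wg_0'(w)/g_0(w)\to\gamma$ as $w\to\infty$, uniformly in the family. In the finite plane, $g_0'$ has only inverse square-root singularities, at distinct points.

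On $\Lambda$ we have $r(z)\ge(1+|z|)/C$. Hence $|\log|F'(z)||\le C\log(2+|z|)$ there, with $C$ independent of the state and of $k_0$. For large $k_0$, it follows that $|(F\circ g)'|^\nu$ is integrable for $\nu=p,q$, uniformly over states and resets. Also $|(F\circ g)'(0)|$ is bounded below. This proves (i).

For (ii), we claim that $|G'(z)|\le C\|G\|/(1+|z|)$ on $\Lambda$. If $|z|\ge1/2$ this holds because $\im z\ge|z|/4$. If $|z|\le1/2$ it follows from Koebe's theorem in the unit disk. The bound on $|G(z)-G(0)|$ follows by integration. Moreover
\[
\|G\circ g\|\le C\|G\|\sup_{w\in\HH}\frac{|g'(w)|\im w}{1+|g(w)|}.
\]
Outside a bounded set depending on $k_0$, the ratio is at most $2\gamma$. On that set it is at most $\im g(w)\le C(k_0)\eps$. We choose $k_0$ large and then $\eps$ small.

For (iii), each symbol of a reset has $\eps\le|y|\le1/2$. By \eqref{eq:W} and \eqref{eq:Mnew}, its density is at least $1/(CM_p)$, and it multiplies $M_p$ by at most $C$.
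\end{proof}

Put $K_1=30C_1$, and call a time $j$ \emph{good} if $X_j\le K_1$. Apply Lemma \ref{lem:tight} with $t=k$, and then Lemma \ref{lem:reset}(iii) at good times that are at least $k_0$ apart. For $k\ge V_0$ we obtain, with probability at least $1-Ce^{-k/C}$,
\begin{equation}\label{eq:good}
\parbox{0.85\textwidth}{at least $9/10$ of the times $1,\dots,k$ are good, and the first $k$ symbols contain at least $k/C$ disjoint resets.}
\end{equation}

\subsection{Coupling}

Two chains never reach the same state, but they can be made to use the same symbols. The argument follows the coupling method for chains of infinite order, which goes back to Harris \cite{Har}.

\begin{proposition}\label{prop:couple}
Two limit chains, with initial complexities $V_0$ and $\tilde V_0$, can be coupled so that their symbols agree after a random time $\tau$, where
\[
\PP(\tau>k)\le Ce^{-k/C}\qquad\text{for all }k\ge V_0+\tilde V_0.
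\]
\end{proposition}

\begin{proof}
We run the chains independently until a time that is good for both, and then start an \emph{attempt}. Its first stage consists of $N$ blocks of length $k_0$, where $N$ is a large constant. By Lemma \ref{lem:reset}, with probability at least $\delta^N$ for some $\delta>0$, we can make both chains take the same $N$ resets. If that fails, the attempt ends. In the second stage we couple the successive symbols maximally, and the attempt ends when they first differ. After an attempt ends, we resume independent steps and repeat.

We show that the second stage ends at its $(k+1)$th step with probability at most $Ce^{-(k+N)/C}$.

Let $F$ and $\tilde F$ be the two functions at the start of the attempt. Let $G_k$ be the composite of all the maps $\mathsf T$ from then until $k$ steps into the second stage. By Lemma \ref{lem:reset}(i), this map is the same for both chains as long as their symbols agree, and it takes values in $\Lambda$. The ratio of the two densities for the next symbol is a constant times $\exp(p\,h(G_k(y)))$, where
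\[
h=\log|F'|-\log|\tilde F'|,\qquad|\nabla h(z)|\le\frac C{1+|z|}\quad\text{on }\Lambda.
\]
Put $L(z)=\log(z+i)$. The gradient bound gives
\begin{equation}\label{eq:hL}
|h(z)-h(z')|\le C|L(z)-L(z')|,\qquad z,z'\in\Lambda.
\end{equation}
Indeed, when the right side is small we can integrate along the segment from $z$ to $z'$. Otherwise we use a path that runs along the imaginary axis.

The function $L$ is univalent on $\HH$ and regular with respect to $\{-1,1\}$, and $\|L\|\le1$. So after the first reset, $L$ composed with the maps so far is univalent and regular with respect to the common set $S$. Its Bloch seminorm never increases, and it is halved by each reset.

Let $N_k$ be the number of disjoint resets completed so far in the attempt, and consider the last of them. Apply Lemma \ref{lem:reset}(ii) at the start of this reset, and use \eqref{eq:T} to bound the maps from there on. This shows that the oscillation of $L\circ G_k$ on $\{y\in\overline\HH:|y|\le R\}$ is at most
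\begin{equation}\label{eq:osc}
C2^{-N_k}\Big(\log(2+R)+\sum_j\log(1+|y_j|)\Big),
\end{equation}
where the sum is over the symbols of the attempt.

Both chains start the second stage with $V\le K_*$. We apply Lemma \ref{lem:tight} with $t=k+N$, and \eqref{eq:good}. Outside an event of probability $Ce^{-(k+N)/C}$, we then have $N_k\ge(k+N)/C$. Outside the same event, the sum in \eqref{eq:osc} and both values of $X$ are at most $C(k+N)$.

Take $R=e^{C(k+N)}$, with $C$ large enough that, by \eqref{eq:W}, both laws give $\{|y|>R\}$ probability at most $Ce^{-(k+N)}$. By \eqref{eq:hL} and \eqref{eq:osc}, the ratio of the densities on $\{|y|\le R\}$ is constant up to a factor $1+Ce^{-(k+N)/C}$. So the total variation distance between the laws is at most $Ce^{-(k+N)/C}$, as claimed.

Fix $N$ so large that these bounds sum over $k$ to at most $1/2$. Then, given the past, each attempt lasts for ever with probability at least $\delta^N/2$. Otherwise its length has a uniform exponential tail. So the total length of all the failed attempts has an exponential tail.

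By \eqref{eq:good}, except with probability $Ce^{-k/C}$, at least $4k/5$ of the times $1,\dots,k$ are good for both chains. If the successful attempt has not started by time $k$, then all these times belong to failed attempts. The result follows.
\end{proof}

\subsection{The sum of the signs}

Define the \emph{reference chain} to be the limit chain started from $F(w)=4/(w+2i)$ and $S=\{-1,1\}$. Put $U_n=s_1+\dots+s_n$. Reflection in the imaginary axis preserves $|F'|$ and $S$, and reverses all the signs. Hence $\E U_n=0$.

\begin{proposition}\label{prop:clt}
There is a constant $v\in(0,\infty)$ such that, for the reference chain, $(n^{-1/2}U_{\lfloor nt\rfloor})_{t\ge0}$ converges in distribution to $(vB_t)_{t\ge0}$, uniformly on compact time intervals.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:Vtail}
\sup_n\PP(V_n>x)\le Ce^{-x/C}.
\end{equation}
Let $j$ be the last time up to $n$ at which a reset ends, or $0$ if there is none. Then $V_j\le C$. For each fixed $j$, we restart the chain at time $j$. If $n-j\le x/C$, Lemma \ref{lem:tight} bounds the probability that $V_n>x$ by $Ce^{-x/C}$. If $n-j>x/C$, then \eqref{eq:good} bounds the probability that no further reset occurs by $Ce^{-(n-j)/C}$. Summing over $j$ gives \eqref{eq:Vtail}.

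At any time $n$ we can couple the chain with a new reference chain that is independent of the past. By Proposition \ref{prop:couple} and \eqref{eq:Vtail}, the increment $U_{n+m}-U_n$ then differs from the corresponding sum $U_m'$ of the new chain by an error whose $L^4$ norm is at most $C$. Doing this at times $0,m,2m,\dots$ gives
\begin{equation}\label{eq:blocks}
U_{km}=\sum_{l=1}^k\big(U_m^{(l)}+e_l\big),\qquad\|e_l\|_4\le C,
\end{equation}
where the $U_m^{(l)}$ are independent copies of $U_m$.

Let $m$ run through the powers of $2$. Taking $k=2$ in \eqref{eq:blocks} gives $|\|U_{2m}\|_2-\sqrt2\|U_m\|_2|\le C$. So $m^{-1/2}\|U_m\|_2$ converges to a finite limit $v$. It also gives
\[
\|U_{2m}\|_4\le(2\|U_m\|_4^4+Cm^2)^{1/4}+C,
\]
so $\|U_m\|_4\le C\sqrt m$. The same bound holds for the increment over any interval of length $m$. By dyadic decomposition, it holds for the maximal increment within such an interval.

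Now choose $m\asymp n^{2/3}$. By Donsker's theorem for triangular arrays \cite{Bil}, the sums of the $U_m^{(l)}$, divided by $\sqrt n$, converge to $vB$. The errors $e_l$ contribute $O(n/m)$ in $L^4$. The largest fluctuation within a block is $O((nm)^{1/4})$ in $L^4$. Both are $o(\sqrt n)$.

It remains to show that $v>0$. Consider the martingale $\mathcal M_j=\E[U_n\mid\text{first }j\text{ symbols}]$. Coupling with a reference chain at time $j$ gives
\[
|\mathcal M_j-U_j|\le C(1+V_j).
\]
By \eqref{eq:Vtail}, there is a constant $x$ with $\PP(V_j\le x)\ge1/2$ for all $j$. Suppose that $V_j\le x$ and that the next $lk_0$ symbols form $l$ resets. Then $U$ increases by $l(k_0-2)\ge l$, and $V\le K_*$ at the end. For a large constant $l$, the martingale therefore increases by at least $1$. By Lemma \ref{lem:reset}, this event has probability bounded below, uniformly in $j$ and $n$. Summing the variances of the martingale increments over disjoint blocks gives $\|U_n\|_2^2\ge n/C$ for large $n$.
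\end{proof}

\section{Limit distributions}\label{sec:limit}

We now return to the growth model. The limit chain may magnify an error by a constant factor at each step. This does no harm, because Lemma \ref{lem:condense} makes the initial error far smaller than $e^{-1/c}$.

\begin{proposition}\label{prop:transfer}
Fix $T>0$. The growth model can be coupled with a limit chain so that, with probability tending to $1$ as $c\to0$, we have $V_0\le Cn_1\log(1/c)$ and
\[
|\xi_{n_1+k+1}-\xi_{n_1+k}-s_k\beta|\le e^{-1/c}\qquad\text{for }1\le k\le T/c.
\]
Here the angles are lifted to $\R$ so that their increments lie in $[-\pi,\pi)$.
\end{proposition}

\begin{proof}
\emph{The initial state.} We work on the event of Lemma \ref{lem:condense}, and write $n=n_1$, $\xi=\xi_{n+1}$ and $r=r_n(\xi)$. Choose $\lambda\in(1/2,1)$ so that $\xi\pm\lambda$ are at distance at least $c$ from $S_n$. The map
\[
\chi(w)=\xi+\frac{\lambda w}{1+\sqrt{1-w^2}}
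\]
sends $\HH$ onto the half-disk of radius $\lambda$ about $\xi$. So $F_n\circ\chi$ is univalent on $\HH$.

This function is regular with respect to the set formed by $\pm1$ and the preimages of $S_n\cap(\xi-\lambda,\xi+\lambda)$. For bounded arcs, this follows from Lemma \ref{lem:regular} and \eqref{eq:poincare}. For the two unbounded arcs, $\chi$ continues to a univalent map from each half-plane $\{\pm\re w>1\}$ into $\{z\in\HH:|z-\xi|<1+\sqrt2\}$, where $F_n$ is univalent.

After rescaling, $F_n\circ\chi$ defines the initial state of the limit chain. On the semicircle, and within $c/2$ of its ends, we have $|F_n'|\le C/c$ by \eqref{eq:basic}. Since $\chi'$ has only inverse square-root singularities, it follows that
\[
M_\nu\le c^{-C}\frac{I_\nu(n)}{|F_n'(\xi)|^\nu r},\qquad\nu=p,q.
\]
Hence $V_0\le Cn_1\log(1/c)$. By Lemma \ref{lem:tight}, with probability tending to $1$,
\begin{equation}\label{eq:crude}
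X_k,\ Y_k,\ \log|y_k|\le c^{-2}\qquad\text{for all }k\le T/c.
\end{equation}
We stop the coupling if this fails.

\emph{The induction hypothesis.} Let $R=\exp(c^{-3})$ and $\mathcal B=[-R,R]+i[0,R]$. Consider step $k$ of the limit chain, with state $(F,S)$. Write $n=n_1+k$ and $\xi=\xi_{n+1}$. We maintain a length $\ell\le C\exp(-c^{-10})$ and an increasing map $\iota:[-R,R]\to\R$ with $\iota(0)=0$. We extend $\iota$ to $\mathcal B$ by $\iota(x+iv)=\iota(x)+iv$. They satisfy the following, with $\eps_k=C^{k+1}\exp(-c^{-9})$.
\begin{enumerate}
\item[(H1)] The map $\iota-\mathrm{id}$ is $\eps_k$-Lipschitz. For real $x\in[-R,R]$, we have $x\in S$ if and only if $\xi+\ell\iota(x)\in S_n$.
\item[(H2)] On $\mathcal B\setminus S$, the function $\log|F_n'(\xi+\ell\iota(w))|-\log|F'(w)|$ is within $\eps_k$ of a constant.
\item[(H3)] $Z_n\le C\exp(c^{-2})\int_{\xi-\ell}^{\xi+\ell}|F_n'|^p$.
\end{enumerate}
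Note that $\eps_k\le\exp(-c^{-8})$ for $k\le T/c$ and small $c$.

We shall use one observation twice. Suppose that (H1) and (H2) hold for some other map of $\mathcal B$ that preserves the real axis. That map differs from the extension of its boundary values by at most $2\eps_k\im w$. By Koebe's theorem, (H1) and (H2) then hold for this extension, with $C\eps_k$ in place of $\eps_k$.

At $k=0$, we apply this observation to $\chi$, suitably rescaled, with $\ell\asymp r$. Lemma \ref{lem:condense} gives (H3).

\emph{Coupling the next symbol.} Write $\varphi(\xi_{n+2}-\xi_{n+1})=\ell\hat y$, and let $\hat s$ be the sign of $\xi_{n+2}-\xi_{n+1}$. The law of $(\hat s,\hat y)$ is given by \eqref{eq:step}. For $|\hat y|\le2R$, the factor $J(\ell\hat y)$ equals a constant times $1/|\hat y|$, up to a relative error $C\ell^2R^2/c\le\exp(-c^{-9})$.

By \eqref{eq:basic}, the part of \eqref{eq:step} with $|\hat y|>R/2$ is at most $CZ_n(\sqrt c/(\ell R))^{p-1}$. The part with $|\hat y|\le1$ is at least $C^{-1}(\sqrt c/\ell)^{p-1}\int_{\xi-\ell}^{\xi+\ell}|F_n'|^p$. So (H3) gives
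\[
\PP(|\hat y|>R/2)\le C\exp(c^{-2})R^{1-p}.
\]
The same bound holds for the limit chain, by \eqref{eq:W}. Using (H1) and (H2) on the remaining region, we can couple the two steps so that $(\hat s,\hat y)=(s,\iota(y))$, except with probability $\exp(-c^{-2})$. These probabilities have vanishing sum over $k\le T/c$.

\emph{Propagating the hypothesis.} By \eqref{eq:phi}, near the base point $s\beta$ we have
\[
\varphi(s\beta+A_s(w))=j_s(w).
\]
Here $A_s$ is analytic near $0$ and real on the real axis, with $A_s(0)=0$ and $A_s'(w)=a_c(1+O(|w|/c))$, where $a_c\asymp c^{-1/2}$. Therefore
\[
F_{n+1}(\xi+s\beta+A_s(w))=F_n(\xi+j_s(w)).
\]
In particular $|\xi_{n+2}-\xi_{n+1}-s\beta|\le Ca_c\ell^2R^2\le e^{-1/c}$, which is the required bound.

By \eqref{eq:T} and \eqref{eq:crude}, $\mathsf T$ maps $\mathcal B$ into itself. Also $\iota$ preserves each quadrant. So we can define
\[
\ell_{\rm new}=a_c\ell^2\rho\le\ell,\qquad
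\iota_{\rm new}(w)=\frac{A_s\big(j_s^{-1}(\ell\iota(\mathsf T(w)))\big)-A_s\big(j_s^{-1}(\ell\iota(y))\big)}{\ell_{\rm new}}.
\]
We have $\iota(z)/z=1+O(\eps_k)$, and the differential of $\iota$ is within $\eps_k$ of the identity. By the chain rule, the differential of $\iota_{\rm new}$ is within $C\eps_k$ of the identity, and (H2) holds at the next step with $C\eps_k$. The singular points correspond by construction. The observation above now gives (H1) and (H2) at step $k+1$.

Finally, the comparison of densities shows that $Z_{n+1}$, divided by the mass within $\ell_{\rm new}$ of $\xi_{n+2}$, is at most $CW_p/u_p=Ce^{Y_{k+1}}$. By \eqref{eq:crude}, this gives (H3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (a) is contained in Proposition \ref{prop:transfer}.

For (b), put $n_2=\lceil c^{-4/5}\rceil$. The initial state in Proposition \ref{prop:transfer} has $V_0=o(n_2)$. By Proposition \ref{prop:couple}, with probability tending to $1$, its signs agree with those of a reference chain from step $n_2-n_1$ onwards. Hence, uniformly for $n_2\le n\le T/c+1$,
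\[
\theta_n-\theta_{n_2}=-\beta\,(U_{n-n_1}-U_{n_2-n_1})+o(1).
\]
We have $\beta\sim2\sqrt c$ and $cn_2\to0$. By Proposition \ref{prop:clt}, the right side at $n=\lfloor t/c\rfloor$ converges to $2vB_t$. By rotation invariance, $\theta_{n_2}$ is uniform modulo $2\pi$ and independent of the later increments. Set $\kappa=4v^2$.

Let $W^c$ be the driving function of the cluster, and let $W$ be that of radial SLE$_\kappa$. By Skorokhod's representation theorem, we may assume that $\int_0^T|e^{iW^c_t}-e^{iW_t}|dt\to0$ almost surely. The solution of \eqref{eq:loewner} is $\Psi_t(z)=z_t$, where
\[
\dot z_u=z_u\frac{z_u+e^{iW_{t-u}}}{z_u-e^{iW_{t-u}}},\qquad z_0=z.
\]
Since $|z_u|$ increases, the vector field is uniformly Lipschitz in both $z_u$ and $e^{iW}$ along trajectories started in a compact subset of $\Delta$. Gr\"onwall's inequality gives the convergence in (b).
\end{proof}

\section{An example of exclusion}\label{sec:example}

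As in \cite{TT}, colour the upper half of the unit circle red and the lower half blue, and give each particle the colour of the boundary point to which it is attached. In HL(0) the competition between the colours is decided only after a number of particles of order $c^{-3/2}$ \cite{NT,TT}. In the SLE phase it is decided before the cluster has gained any macroscopic capacity.

\begin{corollary}
Let $-2<\eta<-1$ and $T>0$. With probability tending to $1$ as $c\to0$, all particles with index between $c^{-4/5}$ and $T/c$ have the same colour.
\end{corollary}

\begin{proof}
The two interface points lie in $S_0$, so each arc of $\R\setminus S_n$ has a single colour. Use the coupling of Proposition \ref{prop:transfer}. By \eqref{eq:good}, with probability tending to $1$, the limit chain completes a reset within its first $c^{-4/5}/2$ steps. Suppose that this reset starts at step $k$, and put $n=n_1+k$.

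The interval $[0,y_{k+1}]$ contains no point of $S$. By (H1), it corresponds to part of a single arc $I$ of $\R\setminus S_n$, to which particles $n+1$ and $n+2$ are both attached. After the first two steps of the reset, the only real points in the image of the composite map lie in $[0,y_{k+1}]$.

Now trace a later attachment point backwards under the maps $\mathsf T$. It stays in $\mathcal B$, and it corresponds under $\iota$ to the true trajectory for as long as it is real. So either it leaves the real axis on a particle with index greater than $n$, or it ends in $I$. By induction, every later particle has the colour of $I$.
\end{proof}

\begin{remark}
The proof gives $\kappa(\eta)=4\lim_{j\to\infty}2^{-j}\operatorname{Var}(U_{2^j})$. Independent signs would give the value $4$ found in \cite{Hig}. We do not know how $\kappa(\eta)$ varies on $(-2,-1)$.
\end{remark}

\end{document}
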